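\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath,amsfonts}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}

\title{Hypersurfaces of bidegree $(2,2)$\\ which are not stably rational}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We show that a very general complex hypersurface of bidegree $(2,2)$ in
$\mathbb{P}^m\times\mathbb{P}^n$ is not retract rational, hence not stably
rational, when $m\leq n\leq \frac12m^2-Cm^{7/4}$, where $C$ is an absolute
constant. This range is asymptotically optimal, as the hypersurface is rational
for $n\geq\frac12(m+1)(m+2)$. The result settles the last undecided multidegree
for hypersurfaces in $(\mathbb{P}^N)^r$, with $r\geq2$ and $N$ large. The proof
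degenerates to a hypersurface singular along a variety birational to a product of
elliptic curves. It specializes rational curves instead of the diagonal, and rests
on a Noether--Lefschetz statement for two double covers of Grassmannians.
\end{abstract}

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field. One
calls $X$ {\it retract rational} if there are nonempty open sets $U\subset X$,
$V\subset\mathbb{A}^N$ and morphisms $U\rightarrow V\rightarrow U$ whose
composite is the identity. A stably rational variety is retract rational, and a
retract rational variety has a Chow-theoretic decomposition of the diagonal.

Voisin \cite{voisin} showed that this last property passes to the
desingularization of a nodal degeneration, and deduced that the very general
quartic double solid is not stably rational. Her method was extended to worse
singularities in \cite{ctp}, \cite{schreieder}. It has recently reached all
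dimensions: Hotchkiss \cite{hotchkiss} and B\"ohning, Graf von Bothmer, Pirutka
and Zhang \cite{bbpz} proved that very general hypersurfaces of degree at least $4$
in projective space have no decomposition of the diagonal. Liang and Xu
\cite[Theorems 1.4 and 1.6]{liangxu} proved the same for very general hypersurfaces
of multidegree $(d_1,\ldots,d_r)$ in $(\mathbb{P}^N)^r$, where $r\geq2$ and all
$d_i\geq2$, with the single exception of the bidegree $(2,2)$.

This exception is the subject of the present paper. Throughout, a complex
hypersurface is called {\it very general} if the coefficients of its equation are
algebraically independent over $\mathbb{Q}$.

\subsection{Stable rationality in bidegree $(2,2)$}

A smooth hypersurface $X\subset\mathbb{P}^m\times\mathbb{P}^n$ of bidegree $(2,2)$,
with $2\leq m\leq n$, is a Fano variety fibered in quadrics over each factor.
Write its equation as $\sum_{i\leq j}x_ix_jQ_{ij}(z)=0$. If
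\begin{equation}\label{eqrational}
n\geq\tfrac12(m+1)(m+2),
\end{equation}
the quadrics $Q_{ij}$ have a common zero. This gives a section of
$X\rightarrow\mathbb{P}^m$, so $X$ is rational.

In the other direction, the very general $X$ is not stably rational for
$(m,n)=(2,2)$ (see \cite{bb}) and for $(m,n)=(2,3)$, by Hassett, Pirutka and
Tschinkel \cite{hpt}. We refer to \cite{no}, \cite{fl} for further work in low
dimension. We know of no earlier result of this kind in bidegree $(2,2)$ which
holds in unbounded dimension. We prove that (\ref{eqrational}) is asymptotically
the true threshold.

\begin{theo}\label{theomain} (Cf. Section \ref{secappli}.) There is a constant $C$
such that, for all positive integers $m,\,n$ with
\begin{equation}\label{eqrange}
m\leq n\leq \tfrac12m^2-Cm^{7/4},
\end{equation}
a very general hypersurface of bidegree $(2,2)$ in
$\mathbb{P}^m\times\mathbb{P}^n$ is not retract rational. In particular, it is not
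stably rational.
\end{theo}

The pair $m=n=N$ satisfies (\ref{eqrange}) for large $N$, and a general
hypersurface which is linear in one group of variables is rational. Together with
the theorems of Liang and Xu, this gives:

\begin{coro}\label{coroclass} There is an integer $N_0$ with the following
property. Let $N\geq N_0$ and $r\geq2$, and let $X\subset(\mathbb{P}^N)^r$ be a very
general hypersurface of multidegree $(d_1,\ldots,d_r)$, with all $d_i\geq1$. Then
$X$ is retract rational, stably rational or rational if and only if $d_i=1$ for
some $i$.
\end{coro}

Thus, by \cite{hotchkiss} and \cite{bbpz}, the cubic is the only very general ample
hypersurface in a power of $\mathbb{P}^N$, $N\geq N_0$, whose stable rationality
remains undecided.

\begin{rema}{\rm If $n>m$, a general hypersurface of bidegree $(2,2)$ containing
$\mathbb{P}^m\times\{z\}$ is smooth, because $n$ general quadrics in $\mathbb{P}^m$
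have no common zero. It is rational. So for $m<n$ in the range (\ref{eqrange}),
the family has both rational and stably irrational smooth members, as was found in
\cite{hpt} for $(m,n)=(2,3)$.}
\end{rema}

\subsection{Degeneration along a non-uniruled subvariety}

The nodes in Voisin's theorem are harmless because their exceptional divisors are
quadrics with a rational point. We use the opposite situation. Suppose that a
hypersurface has double points along a subvariety $\Sigma$. The quadratic part of
its equation is a quadratic form on the normal space to $\Sigma$, defined over the
function field of $\Sigma$. We call it the {\it normal form}.

\begin{theo}\label{theocritintro} (Cf. Theorem \ref{theocrit}.) Suppose that an
ample hypersurface in a product of projective spaces has double points along a
non-uniruled subvariety of positive dimension, with anisotropic normal form. Then
a very general hypersurface of the same multidegree is not retract rational.
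\end{theo}

No unramified cohomology class is needed, and nothing is assumed about the other
singularities. The proof is a form of the specialization of $R$-equivalence, due to
Madore and Koll\'ar (see \cite{kollar}), which Hotchkiss and Stapleton \cite{hs}
have also applied to rationality questions. Strata lying over a curve of positive
genus are used in a related way, through the motivic volume, by Gong, Liang and Xu
\cite{glx}.

To apply Theorem \ref{theocritintro}, we cut out $\Sigma$ by one equation at a time,
and take a sum of products of two such equations, with weights of very different
sizes. This device comes from \cite{bbpz}, where it is applied to the $2\times2$
minors defining a Segre variety; see also the graph coordinates of \cite{liangxu}.
Each step adds a monomial to the diagonal of the normal form.

The difficulty in bidegree $(2,2)$ is that this process needs two initial steps
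whose coefficient is $1$, and the form $\langle1,1\rangle$ is isotropic. We replace
the first of these steps by a form of rank five, attached to a quadratic complex of
lines in $\mathbb{P}^5$. It stays anisotropic after adding $\langle1\rangle$, for a
Hodge-theoretic reason (Proposition \ref{propseed}). This reverses the argument of
\cite{hpt}, where Hodge classes are used to produce multisections of odd degree.

\begin{rema}\label{remalimits}{\rm Let us say what is not proved here. The constant
$C$ is effective but large, and we obtain nothing for small $m$. We do not decide
whether the hypersurfaces of Theorem \ref{theomain} have a decomposition of the
diagonal. Above all, the main open problem of the subject, the stable irrationality
of very general cubics of dimension at least $4$ (see \cite{egfs} for dimension
$3$), is out of reach of this method. Indeed, a cubic singular along a nonlinear
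subvariety contains its secant lines, and these give isotropic normal vectors.}
\end{rema}

\section{A specialization argument for rational curves}\label{secspec}

Let $k$ be an uncountable algebraically closed field of characteristic $0$. Let
$\mathbb{P}$ be a product of projective spaces over $k$, of dimension at least $2$,
and let $\mathcal{L}$ be an ample line bundle on it. Let $\Sigma\subset\mathbb{P}$ be
an integral subvariety, with generic point $\eta$ and function field $K$, and let
$N$ be the normal space to $\Sigma$ at $\eta$. We trivialize $\mathcal{L}$ near
$\eta$. A section $F$ of $\mathcal{L}$ lying in $\mathfrak{m}_\eta^2$ then defines a
quadratic form $q$ on the $K$-vector space $N$.

\begin{theo}\label{theocrit} Assume that

(i) $\Sigma$ has positive dimension and is not uniruled;

(ii) there is a section $F$ of $\mathcal{L}$ lying in $\mathfrak{m}_\eta^2$ whose
normal form $q$ is anisotropic over $K$.

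Then a very general complex hypersurface of the multidegree of $\mathcal{L}$ is not
retract rational.
\end{theo}

Hypothesis (i) cannot be dropped: a double hyperplane in projective space has an
anisotropic normal form of rank one, and it deforms to smooth quadrics.

\begin{proof}[Proof of Theorem \ref{theocrit}] We first choose a smoothing. The
tangent bundle of $\mathbb{P}$ is generated by the linear vector fields on the
factors, and $\Sigma\neq\mathbb{P}$ by (i). So one of these vector fields, say
$\partial$, has nonzero image $v_0$ in $N$. It acts on multihomogeneous polynomials
and preserves the multidegree. Put $F'=\frac12\partial^2F$. Then
$$g:=F'(\eta)=q(v_0)\neq0.$$
Choose a section $F''$ whose coefficients are algebraically independent over the
field generated by those of $F$ and $F'$. Let $X\subset\mathbb{P}_{k(t)}$ be defined
by
\begin{equation}\label{eqfamily}
F=t^2F'+t^3F''.
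\end{equation}
The coefficients of this equation are algebraically independent over $\mathbb{Q}$.
So $X$ is smooth and geometrically integral, and both $X_{\overline{k(t)}}$ and any
very general complex hypersurface are obtained from the geometric generic
hypersurface by extension of an algebraically closed ground field. Retract
rationality is invariant under such extensions, by spreading out. It therefore
suffices to show that $X_{\overline{k(t)}}$ is not retract rational.

Let $\widetilde{\mathbb{P}}$ be the blow-up of $\mathbb{P}\times\mathbb{A}^1_t$ along
$\Sigma\times\{0\}$, and let $\mathcal{X}$ be the closure of $X$ in it. The fiber of
$\widetilde{\mathbb{P}}$ over $t=0$ is the union of the exceptional divisor $E$ and
the strict transform $\mathbb{P}'$ of $\mathbb{P}\times\{0\}$. Let $f_1,\ldots,f_c$ be
a minimal system of generators of $\mathfrak{m}_\eta$. The fiber $E_\eta$ is the
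projective space of $N\oplus K$, with coordinates $(v:s)$ corresponding to
$(f_1:\ldots:f_c:t)$. It meets $\mathbb{P}'$ along $s=0$, and by (\ref{eqfamily}) it
meets $\mathcal{X}$ along the quadric
\begin{equation}\label{eqquadric}
q(v)=gs^2.
\end{equation}
Let $T$ be the set of $K$-points of the special fiber $\mathcal{X}_0$ which lie over
the tautological point $\eta\in\mathbb{P}(K)$. These are the $K$-points of
(\ref{eqquadric}). The set $T$ contains $(v_0:1)$, and by (ii) no point of $T$ lies on
$\mathbb{P}'$.

\begin{lemm}\label{letrap} If a $k$-morphism
$h:\mathbb{P}^1_K\rightarrow\mathcal{X}_0$ sends one $K$-point into $T$, it sends all
$K$-points into $T$.
\end{lemm}
\begin{proof} The image of $h$ is irreducible and is not contained in $\mathbb{P}'$, so
it lies in $E$. Projecting to $\mathbb{P}$, we get a $K$-morphism
$\mathbb{P}^1_K\rightarrow\Sigma_K$ passing through $\eta$. If it were nonconstant, it
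would spread out to a dominant family of rational curves on $\Sigma$, contradicting
(i). So it is constant, equal to $\eta$.
\end{proof}

\begin{lemm}\label{lechain} Let $\mathcal{C}$ be obtained from
$\mathbb{P}^1_{K[[\epsilon]]}$ by successive blow-ups of closed points. Then any two
$K$-points of its special fiber are joined by a chain of curves isomorphic to
$\mathbb{P}^1_K$, in which consecutive curves have a $K$-point in common.
\end{lemm}
\begin{proof} We use induction on the number of blow-ups. The strict transform of a
$\mathbb{P}^1_K$ is isomorphic to it. If the center is not a $K$-point, the blow-up
does not change the set of $K$-points. If it is a $K$-point, the exceptional curve is
a $\mathbb{P}^1_K$, and it meets the strict transform of each $\mathbb{P}^1_K$ through
the center in a $K$-point.
\end{proof}

Suppose now that there is a retraction $U\rightarrow V\rightarrow U$ over
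$\overline{k(t)}$, with $U$ open in $X$ and $V$ open in an affine space. For a
suitable $\epsilon=t^{1/e}$, it is defined over $k((\epsilon))$, and $U$ has a
$k((\epsilon))$-point $p_0$. Put $L=K((\epsilon))$. The specialization of $p_0$ to
$\mathcal{X}_0$ lies over a closed point of $\mathbb{P}$. As $\dim\Sigma>0$, it does not
belong to $T$.

Near $(v_0:1)$, the equation of $\mathcal{X}$ is congruent to $q(v)-g$ modulo $t$.
Since $q(v_0)\neq0$, the morphism $\mathcal{X}\rightarrow\mathbb{A}^1$ is smooth at this
point. By Hensel's lemma, the points of $X(L)$ specializing to $(v_0:1)$ form a
nonempty open set for the $\epsilon$-adic topology. Such a set is Zariski dense, so it
contains a point $p_1\in U(L)$.

Join the images of $p_0$ and $p_1$ in $V$ by a line, and apply $V\rightarrow U$. We get
a morphism $\mathbb{P}^1_L\rightarrow X$ sending $0$ to $p_0$ and $1$ to $p_1$. By
elimination of indeterminacy \cite[Theorem 9.2.7]{liu}, it extends to a morphism
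$\mathcal{C}\rightarrow\mathcal{X}$, with $\mathcal{C}$ as in Lemma \ref{lechain}. The
sections $0$ and $1$ meet the special fiber of $\mathcal{C}$ in $K$-points, and the
second of these is sent into $T$. By Lemmas \ref{lechain} and \ref{letrap}, so is the
first. This is a contradiction.
\end{proof}

\section{An anisotropic quadric bundle}\label{secseed}

Let $W=\mathbb{C}^6$, and let $R$ be a quadratic form on $\bigwedge^2W$. Put
$$K_0=\mathbb{C}(\xi_2,\xi_3,\xi_4,\xi_5),\qquad
\bar\xi=(1,0,\xi_2,\xi_3,\xi_4,\xi_5)\in W\otimes K_0.$$
Thus $\bar\xi$ is the generic point of a hyperplane $\mathbb{P}(H)\subset\mathbb{P}(W)$.

\begin{prop}\label{propseed} For very general $R$, the quadratic form
$(s,v)\mapsto s^2-R(\bar\xi\wedge v)$ on $K_0\oplus(W\otimes K_0)/\langle\bar\xi\rangle$
is anisotropic.
\end{prop}

\begin{proof} We use the following lemma, in which integral cohomology is taken
modulo torsion.

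\begin{lemm}\label{leNL} Let $G={\rm Gr}(2,r)$ with $r=5$ or $6$, and let
$d=\dim G=2r-4$. Let $\pi:Y\rightarrow G$ be the double cover branched along a very
general $B\in|\mathcal{O}_G(2)|$. Then every Hodge class in $H^d(Y,\mathbb{Z})$ lies in
$\pi^*H^d(G,\mathbb{Z})$.
\end{lemm}

Granting the lemma, let $G={\rm Gr}(2,W)$ and $G'={\rm Gr}(2,H)$. Let $Y\rightarrow G$ be
the double cover $s^2=R$, and let $Y'$ be the preimage of $G'$. Lemma \ref{leNL} applies
to both $Y$ and $Y'$. The incidence variety
$$\widetilde{G}=\{(\xi,\ell)\in\mathbb{P}(H)\times G,\ \xi\in\ell\}$$
is the blow-up of $G$ along $G'$, which has codimension $2$. It is also a
$\mathbb{P}^4$-bundle over $\mathbb{P}(H)=\mathbb{P}^4$. Hence
$\mathcal{Q}=Y\times_G\widetilde{G}$ is the blow-up of $Y$ along $Y'$, and the generic
fiber of $\mathcal{Q}\rightarrow\mathbb{P}(H)$ is the quadric defined by our form.

The blow-up formula gives decompositions
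$$H^8(\mathcal{Q},\mathbb{Z})=H^8(Y,\mathbb{Z})\oplus H^6(Y',\mathbb{Z}),\qquad
H^8(\widetilde{G},\mathbb{Z})=H^8(G,\mathbb{Z})\oplus H^6(G',\mathbb{Z}),$$
compatible with Hodge structures and with pull-back. So every integral Hodge class of
degree $8$ on $\mathcal{Q}$ is pulled back from an integral class on $\widetilde{G}$. As
$\mathcal{Q}\rightarrow\widetilde{G}$ has degree $2$, two such classes have even
intersection number. But an isotropic vector would give a rational section of
$\mathcal{Q}\rightarrow\mathbb{P}(H)$, whose closure has intersection number $1$ with a
general fiber.
\end{proof}

\begin{proof}[Proof of Lemma \ref{leNL}] For $r=5$, $Y$ is a Gushel--Mukai sixfold and
the statement is known, see \cite{dk}. We treat both cases together. Write
$H^d(Y,\mathbb{Q})=\pi^*H^d(G,\mathbb{Q})\oplus H^-$, where $H^-$ is the anti-invariant
part for the covering involution.

We first show that $H^-$ is not purely of type $(d/2,d/2)$. The anti-invariant
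cohomology of $Y$ is both the ordinary and the compactly supported cohomology of a
local system on the affine variety $G\setminus B$, so it vanishes outside degree $d$.
The anti-invariant part of $\pi_*\Omega^p_Y$ is $\Omega^p_G(\log B)(-1)$, see
\cite[Lemma 3.16]{ev}. Hence the Hodge number $h^{p,d-p}$ of $H^-$ is the absolute value
of $\chi_p:=\chi(\Omega^p_G(\log B)(-1))$. The residue and restriction sequences give
$$[\Omega^p_G(\log B)]=[\Omega^p_G]+[\Omega_G^{p-1}]-[\Omega_G^{p-1}(\log B)(-2)]$$
in the Grothendieck group. Writing $\chi(p,e)=\chi(\Omega^p_G(-e))$, we get
\begin{align*}
\chi_2&=\chi(2,1)+\chi(1,1)-\chi(1,3)-\chi(0,3)+\chi(0,5),\\
\chi_3&=\chi(3,1)+\chi(2,1)-\chi(2,3)-\chi(1,3)+\chi(1,5)+\chi(0,5)-\chi(0,7).
\end{align*}
Let $U$ and $Q$ be the tautological subbundle and quotient bundle. Then $\Omega^p_G(-e)$
is the sum of the bundles $S_\lambda U\otimes S_{\lambda'}Q^*(-e)$, where
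$\lambda=(\lambda_1,\lambda_2)$ is a partition of $p$ and $\lambda'$ is its transpose. By
Bott's theorem \cite{bott}, such a bundle is acyclic exactly when the sequence
$$(r-\lambda_2-e,\ r-1-\lambda_1-e\,;\ r-2+\lambda'_1,\ r-3+\lambda'_2,\ \ldots,\
1+\lambda'_{r-2})$$
has a repeated entry.

For $r=5$, the only summand in $\chi_2$ which is not acyclic is $\mathcal{O}(-5)=K_G$, so
$\chi_2=1$. For $r=6$, two summands in $\chi_3$ are not acyclic. One is
$\mathcal{O}(-7)$, with Euler characteristic $15$. The other has $\lambda=(2,0)$ and $e=3$.
Its sequence is $(3,0;5,4,2,1)$, so its only cohomology is a one-dimensional $H^6$. Thus
$\chi_3=-16$. In conclusion, $H^-$ has $h^{2,4}=1$ for $r=5$, and $h^{3,5}=16$ for $r=6$.

Next we show that $H^-$ contains no nonzero Hodge class, by the classical monodromy
argument (cf. \cite[Chapter 3]{voisinbook}). The covers $s^2=R$ form a smooth family
over the complement of the discriminant in the vector space $H^0(G,\mathcal{O}_G(2))$.
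The discriminant is an irreducible hypersurface, and over its general point $Y$ has one
node. So the monodromy group is generated by the Picard--Lefschetz reflections in
vanishing cycles, and these cycles are conjugate up to sign. They lie in $H^-$, as
$\pi^*H^d(G,\mathbb{Q})$ is invariant. The monodromy along the loop
$\theta\mapsto e^{i\theta}R$ is the covering involution, so $H^-$ has no nonzero invariant
vector. Therefore no nonzero vector of $H^-$ is orthogonal to all vanishing cycles, and
the vanishing cycles span $H^-$.

For very general $R$, the space of Hodge classes in $H^-$ is stable under monodromy. If it
is nonzero, it pairs nontrivially with some vanishing cycle. It then contains this cycle,
hence all of them, and equals $H^-$. We have just excluded this.

A Hodge class in $H^d(Y,\mathbb{Z})$ is thus of the form $\pi^*\beta$, with
$\beta\in H^d(G,\mathbb{Q})$. To see that $\beta$ is integral, it suffices to show that
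$\pi_*:H_d(Y,\mathbb{Z})\rightarrow H_d(G,\mathbb{Z})$ is onto. By duality, the map
$H_d(Y,B;\mathbb{Z})\rightarrow H_d(G,B;\mathbb{Z})$ is the transfer
$$H^d(Y\setminus B,\mathbb{Z})\rightarrow H^d(G\setminus B,\mathbb{Z}).$$
It is onto, because the affine variety $G\setminus B$ has no cohomology in degree $d+1$
with coefficients in any local system. The exact sequences of the pairs $(Y,B)$ and
$(G,B)$ now give the surjectivity of $\pi_*$.
\end{proof}

\section{Application to hypersurfaces of bidegree $(2,2)$}\label{secappli}

We prove Theorem \ref{theomain} in this section. Put
$\mathbb{P}=\mathbb{P}^m\times\mathbb{P}^n$, over $\mathbb{C}$. The following lemma allows
us to build the normal form in steps.

\begin{lemm}\label{lesteps} Let $\Sigma_0\supset\Sigma_1\supset\ldots\supset\Sigma_\rho$ be
smooth irreducible locally closed subvarieties of $\mathbb{P}$, with $\Sigma_0$ open. Let
$\Sigma$ be the closure of $\Sigma_\rho$, with generic point $\eta$ and function field $K$.
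Let $F_1,\ldots,F_\rho$ be forms of bidegree $(2,2)$ lying in $\mathfrak{m}_\eta^2$. Assume
that $F_i|_{\Sigma_{i-1}}$ vanishes to order two along $\Sigma_i$, and let $q_i$ be the
resulting quadratic form over $K$ on the normal space of $\Sigma_i$ in $\Sigma_{i-1}$ at
$\eta$.

If $q_1\perp\ldots\perp q_\rho$ is anisotropic, then over $k=\overline{\mathbb{C}(\tau)}$ some
linear combination of the $F_i$ has anisotropic normal form along $\Sigma_k$.
\end{lemm}

\begin{proof} The normal space $N$ of $\Sigma$ at $\eta$ is filtered by the subspaces
$N_i=(T_{\Sigma_i}/T_{\Sigma})_\eta$. The normal form $\varphi_i$ of $F_i$, restricted to
$N_{i-1}$, is the pull-back of $q_i$ from $N_{i-1}/N_i$. Choose a complement $M_i$ of $N_i$ in
$N_{i-1}$, and put
$$F=\sum_i\tau^{-2^{\rho-i+1}}F_i.$$
Evaluate the normal form of $F$ on $\sum_j\tau^{2^{\rho-j}}v_j$, with $v_j\in M_j$. The term of
$\varphi_i$ in $v_j,\,v_{j'}$ is multiplied by $\tau$ to the power
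$$2^{\rho-j}+2^{\rho-j'}-2^{\rho-i+1}.$$
This exponent is positive if $j<i$ or $j'<i$. If $j,\,j'\geq i$, the term vanishes unless
$j=j'=i$, and then the exponent is $0$. So in these coordinates the normal form has
coefficients in $K[\tau]$ and reduces to $q_1\perp\ldots\perp q_\rho$ modulo $\tau$. It is
therefore anisotropic over every field $K((\tau^{1/e}))$. The union of these fields contains
$k(\Sigma)$.
\end{proof}

By Theorem \ref{theocrit} and Lemma \ref{lesteps}, Theorem \ref{theomain} follows from:

\begin{prop}\label{propconstr} If $C$ is large enough and $(m,n)$ satisfies
(\ref{eqrange}), there are $\Sigma_i$ and $F_i$ as in Lemma \ref{lesteps}, such that
$q_1\perp\ldots\perp q_\rho$ is anisotropic and $\Sigma$ is birational to a product of
elliptic curves of positive dimension.
\end{prop}

\begin{proof} {\it The variables.} Let $M$ be the least positive integer with
$\binom{M}{2}-M\geq m+n$, and put
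$$J=\lceil6\sqrt{M}\,\rceil,\qquad I=\lceil3\sqrt{J}\,\rceil.$$
Condition (\ref{eqrange}) forces $m\geq(2C)^4$. So $m$, $n$ and $M$ are as large as we wish
when $C$ is large. Consider the sets of variables
$$\mathcal{U}=\{a_0,\ldots,a_I,b_1,\ldots,b_J\},\qquad
\mathcal{W}=\mathcal{U}\cup\{\xi_2,\xi_3,\xi_4,\xi_5\},\qquad
\mathcal{V}=\mathcal{W}\cup\{y_w,\ w\in\mathcal{W}\}.$$
We also write $\xi_1=a_0$ and $\xi=(1,\xi_1,\ldots,\xi_5)$. We have
$|\mathcal{W}|=I+J+5=O(M^{1/2})$ and $I=O(M^{1/4})$. For large $M$,
\begin{equation}\label{eqcount}
M\geq\binom{I}{2}\geq2|\mathcal{W}|,\qquad
\binom{J}{2}\geq(2I+1)|\mathcal{W}|+13M,\qquad
\binom{I}{13}>M^3.
\end{equation}
Choose a set $\mathcal{S}$ of $M$ squarefree monomials of degree $13$ in $a_1,\ldots,a_I$,
such that the products of two distinct elements of $\mathcal{S}$ are pairwise distinct modulo
squares. This can be done one element at a time. A new element need only differ, modulo
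squares, from the at most $M^3$ products of three earlier elements, repetitions being allowed.
The last inequality in (\ref{eqcount}) leaves room for this.

\medskip

{\it The coordinates.} Some homogeneous coordinates on $\mathbb{P}^m$ will be labelled
$x_\mu$, and some on $\mathbb{P}^n$ will be labelled $z_\mu$, where $\mu$ is a monomial in
$\mathcal{V}$. The labels in use are those which appear in Steps 1 to 6 below. On both sides
they include the monomial $1$ and all $v\in\mathcal{V}$. We check at the end that there are
enough coordinates. The remaining coordinates are called {\it spare}.

Let $\Sigma_0$ be the open subset of the affine chart $x_1=z_1=1$ where all $x_v$,
$v\in\mathcal{V}$, are nonzero. We identify $v$ with the function $x_v$, so that each monomial
becomes an invertible function on $\Sigma_0$. We say that $x_\mu$ or $z_\mu$ is {\it fixed} on
$\Sigma_i$ if it equals $\mu$ there. At the start, $x_1$, $z_1$ and the $x_v$ are fixed.

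Except in Step 1, we pass from $\Sigma_{i-1}$ to $\Sigma_i$ as follows. We have a function $f$
on $\Sigma_{i-1}$, two monomials $e,\,e'$, and two forms $B_e,\,B_{e'}$ of bidegree $(1,1)$
which restrict to $ef$ and $e'f$ on $\Sigma_{i-1}$. We put
$$\Sigma_i=\{f=0\}\subset\Sigma_{i-1},\qquad F_i=B_eB_{e'}.$$
Both factors vanish on $\Sigma_i$, hence on $\Sigma$, so $F_i\in\mathfrak{m}_\eta^2$. Moreover
$q_i=\langle ee'\rangle$. We call $ee'$ the {\it coefficient} of the step. In most steps,
$f=\pm(c-\mu)$, where $c$ is a coordinate with label $\mu$ which is not yet fixed, and all other
coordinates occurring in $B_e,\,B_{e'}$ are already fixed. We then say that the step {\it fixes}
$c$.

\medskip

{\it Step 1.} Take $R$ as in Proposition \ref{propseed}, and put
$$F_1=R\big((x_1,x_{\xi_1},\ldots,x_{\xi_5})\wedge(z_1,z_{\xi_1},\ldots,z_{\xi_5})\big).$$
Let $\Sigma_1$ be defined by $z_{\xi_j}=\xi_j$, $1\leq j\leq5$. Then $F_1$ is a quadratic
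expression in bilinear forms vanishing on $\Sigma_1$, and $q_1(v)=R(\xi\wedge v)$ for $v$ modulo
$\xi$.

\medskip

{\it Step 2.} Enumerate $\mathcal{U}$ as $u_0=a_0,u_1,u_2,\ldots$. Fix successively the
coordinates $z_{u_{h+1}}$, using
$$B_e=x_ez_{u_{h+1}}-x_{u_{h+1}}z_e,\qquad (e,e')=(\xi_2,u_h).$$
The coefficients are the $\xi_2u_h$.

\medskip

{\it Step 3.} Fix $z_{a_0a_1}$, using the form $x_1z_{a_0a_1}-x_{a_1}z_{a_0}$ twice. The
coefficient is $1$.

\medskip

{\it Step 4.} For $i=1,\ldots,I$ in turn, fix $z_{a_ic}$ successively for
$c=b_1,\ldots,b_J,a_{i+1}$, omitting the last value when $i=I$. Use
$$B_e=x_ez_{a_ic}-x_cz_{a_ie},$$
with $e=a_{i-1}$, and with $e'=1,b_1,\ldots,b_J$ respectively. This is allowed: $z_{a_i}$ was
fixed in Step 2, and $z_{a_{i-1}a_i}$ was fixed in Step 3 or at the previous value of $i$. The
coefficients are the $a_{i-1}$ and the $a_{i-1}b_j$, each occurring at most once.

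\medskip

{\it Step 5.} We now have three operations, in which $e,\,e'$ may be any two distinct variables
among $b_1,\ldots,b_J$, and $1\leq i\leq I$.

\begin{itemize}
\item[(a)] If one of $x_\mu,\,z_\mu$ is fixed, we can fix the other by $B_e=x_ez_\mu-x_\mu z_e$.
\item[(b)] If $x_\mu$ is fixed, we can fix $x_{a_i\mu}$ by $B_e=x_{a_i\mu}z_e-x_\mu z_{a_ie}$.
\item[(c)] If $z_\mu$ and all $x_{a_ib_j}$ are fixed, we can fix $z_{a_i\mu}$ by
$B_e=x_ez_{a_i\mu}-x_{a_ie}z_\mu$.
\end{itemize}

Use (a) to fix all $z_{y_w}$. Use (b) to fix all $x_{a_iv}$, for $1\leq i\leq I$ and
$v\in\mathcal{V}$. Finally, for each $\mu\in\mathcal{S}$, use (c) twelve times and (a) once to fix
$z_\mu$ and $x_\mu$. Any coordinate which is already fixed is skipped. This takes at most
$(2I+1)|\mathcal{W}|+13M$ operations. By (\ref{eqcount}), we can use a different pair $\{e,e'\}$
each time. The coefficients are then distinct products $b_jb_{j'}$, with $j\neq j'$.

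\medskip

{\it Step 6.} For each $w\in\mathcal{W}$, write $y=y_w$ and make two steps, in which $e,\,e'$ are
distinct variables among $a_1,\ldots,a_I$. First fix $z_{y^2}$ by
$$B_e=x_ez_{y^2}-x_{ey}z_y.$$
Then impose the equation $f=y^3-w^2-1=0$ by
$$B_e=x_{ey}z_{y^2}-x_{ew}z_w-x_ez_1.$$
By (\ref{eqcount}), we can use a different pair $\{e,e'\}$ each time. The coefficients are
distinct products $a_ia_{i'}$, with $1\leq i<i'\leq I$.

\medskip

{\it Step 7.} Set each spare coordinate $f$ equal to zero. Use $B_e=fz_e$ if $f$ is a coordinate on
$\mathbb{P}^m$, and $B_e=fx_e$ if it is a coordinate on $\mathbb{P}^n$. Here $e,\,e'$ are distinct
elements of $\mathcal{S}$ such that $ee'$ is not congruent to any $a_ia_{i'}$ modulo squares. There
are at least
$$\binom{M}{2}-\binom{I}{2}\geq m+n$$
such pairs, so again we can use a different pair each time.

\medskip

Each $\Sigma_i$ is an open subset of a product of affine lines and of copies of the smooth affine
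curve $y^3=w^2+1$. At the end, all labelled coordinates are fixed and all spare ones vanish. So
$\Sigma$ is birational to the product of the elliptic curves $y_w^3=w^2+1$, $w\in\mathcal{W}$. Its
function field $K$ has degree $3^{|\mathcal{W}|}$ over $K_1=\mathbb{C}(\mathcal{W})$.

\medskip

{\it Anisotropy.} The sum of the $q_i$ is defined over $K_1$. It has the form
\begin{equation}\label{eqtotal}
\big(q_1\perp\langle1\rangle\big)\perp\langle\theta_1,\theta_2,\ldots\rangle,
\end{equation}
where the $\theta_h$ are the coefficients of Steps 2, 4, 5, 6 and 7. Let $\nu$ be the lexicographic
monomial valuation of $K_1$ in the variables of $\mathcal{U}$. Its value group is
$\Gamma=\mathbb{Z}^{\mathcal{U}}$, the variables of $\mathcal{U}$ have positive value, and its residue
field is $K_0=\mathbb{C}(\xi_2,\ldots,\xi_5)$.

Modulo squares, the $\theta_h$ are distinct monomials of the types
$$\xi_2u\ (u\in\mathcal{U}),\qquad a_i,\qquad a_ib_j,\qquad b_jb_{j'},\qquad a_ia_{i'},$$
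or squarefree monomials of degree at least $4$ in the $a_i$. Hence the classes of the $\nu(\theta_h)$
in $\Gamma/2\Gamma$ are nonzero. They are pairwise distinct, except that $a_i$ and $\xi_2a_i$ have the
same class.

Group the summands of (\ref{eqtotal}) according to these classes. For a nonzero class, the residue
form is a subform of $\langle1,\xi_2\rangle$, which is anisotropic over $K_0$. The zero class
corresponds to $q_1\perp\langle1\rangle$. This form has integral coefficients, and as $\xi_1=a_0$
reduces to $0$, its reduction is $s^2+R(\bar\xi\wedge v)$. Since $-1$ is a square, Proposition
\ref{propseed} shows that this reduction is anisotropic.

It follows that, on a nonzero vector, each group takes a nonzero value whose valuation lies in the
class of that group. Values coming from different groups cannot cancel, so (\ref{eqtotal}) is
anisotropic over $K_1$. By Springer's theorem \cite[Theorem VII.2.7]{lam}, an anisotropic form remains
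anisotropic over an extension of odd degree. So (\ref{eqtotal}) is anisotropic over $K$.

\medskip

{\it The number of coordinates.} The labels used on $\mathbb{P}^m$ are $1$, the elements of
$\mathcal{V}$, the products $a_iv$, and the elements of $\mathcal{S}$. Their number is at most
$M+C_0M^{3/4}$, for an absolute constant $C_0$. The number of labels used on $\mathbb{P}^n$ is $O(M)$.

By the choice of $M$, we have $M\leq\sqrt{2(m+n)}+4$. As $m\leq n$, this gives $M=O(\sqrt{n})$, so
$\mathbb{P}^n$ has enough coordinates when $n$ is large. By (\ref{eqrange}),
$$M\leq\sqrt{m^2-2Cm^{7/4}+2m}+4\leq m-Cm^{3/4}+5.$$
If $C\geq C_0+5$, we get $M\leq m$ and $M+C_0M^{3/4}\leq m$. So $\mathbb{P}^m$ has enough coordinates as
well. This proves Proposition \ref{propconstr}, and with it Theorem \ref{theomain}.
\end{proof}

\end{document}
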